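\documentclass[11pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{url,hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{fact}[lemma]{Fact}
\newenvironment{proofof}[1]{\smallskip\noindent{\bf Proof of #1.}}{\hspace*{\fill}$\Box$\par\medskip}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1}}
\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\lp}{\mathrm{LP}}
\newcommand{\eps}{\epsilon}

\begin{document}

\title{An Approximation Scheme for General Minimization Objectives\\ on Identical Machines}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper studies the general scheduling problem on identical machines with preemption and migration. All $n$ jobs are available at time $0$, job $j$ has an arbitrary non-decreasing cost function $g_j$, and a schedule with completion times $C_j$ costs $\sum_j g_j(C_j)$. Moseley gave an $O(\log\log nP)$-approximation, where $P$ is the ratio of the largest to the smallest job size. Bansal and Batra improved this to a large unspecified constant.

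This paper gives a $(1+\eps)$-approximation in quasi-polynomial time, for any number of machines and with no bound on the sizes or costs. Such a scheme was known only for one machine and quasi-polynomially bounded numbers. In polynomial time, the paper gives a deterministic $18$-approximation. Neither result can be extended to jobs that arrive over time: that problem is shown to be as hard to approximate as set cover.
\end{abstract}

\section{Introduction}

Schedules are judged by many criteria, among them weighted completion time, norms of completion time, tardiness and the weight of late jobs. Each of these charges every job an amount that grows with its completion time. It is natural to ask how well a single algorithm can do for all such objectives when several machines are available.

\head{Scheduling Model:} In the general scheduling problem (GSP) there are $m$ identical machines and $n$ jobs, all available at time $0$. Job $j$ has a size $p_j$ and its own non-negative, non-decreasing cost function $g_j$. A job may be interrupted and later continued on any machine, but it never runs on two machines at once. The objective is to minimize $\sum_j g_j(C_j)$, where $C_j$ is the completion time of $j$.

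Moseley \cite{Mos19} introduced the multiple machine problem and gave a randomized $O(\log\log nP)$-approximation, where $P$ is the ratio of the largest to the smallest size. He also showed that no bounded ratio is possible without preemption and migration unless $\mathrm{P}=\mathrm{NP}$. The best previous result is the $O(1)$-approximation of Bansal and Batra \cite{BB21}. Their analysis loses factors of $12$ and $9$ in two reductions, and then a further unspecified constant in quasi-uniform sampling. To our knowledge no better ratio was known even in quasi-polynomial time. The problem is strongly NP-hard already on one machine \cite{Law77}.

\head{Results:} The main result is a quasi-polynomial time approximation scheme.

\begin{theorem}\label{thm:qptas}
For every fixed $\eps>0$ there is a deterministic $(1+\eps)$-approximation algorithm for GSP on identical machines. Its running time is $2^{O(\log^{16} n)}$ times a polynomial in the input length.
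\end{theorem}

The number of machines is part of the input, and sizes and costs may be exponentially large. The theorem is new even for $m=1$, where the scheme of Antoniadis et al.\ \cite{AHMVW17} needs quasi-polynomially bounded numbers. It implies that GSP is not APX-hard unless NP has quasi-polynomial time algorithms. The exponent $16$ has not been optimized.

The second result improves the guarantee available in polynomial time.

\begin{theorem}\label{thm:poly}
There is a deterministic polynomial time $18$-approximation algorithm for GSP on identical machines.
\end{theorem}

This paper does not obtain a ratio of $1+\eps$ in polynomial time. That remains open even for one machine.

Moseley \cite{Mos19} asked whether a constant ratio is possible when jobs arrive over time, and Bansal and Batra \cite{BB21} asked for a good linear program in that setting. The last result rules out a constant ratio. Its proof is in Appendix~\ref{sec:hard}.

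\begin{theorem}\label{thm:hard}
There is a constant $c>0$ such that GSP on identical machines with release dates is NP-hard to approximate within $c\log n$. This holds even when the objective is the total weight of late jobs.
\end{theorem}

\head{Overview of Technical Contributions:} Both algorithms choose a deadline for each job. Deadlines can be met exactly when they satisfy one covering constraint for each point in time \cite{Mos19}, and postponing a deadline adds a trapezoid to the coverage \cite{BB21}.

The approximation scheme is recursive. H\"ohn, Mestre and Wiese \cite{HMW14}, building on \cite{BCES06}, showed that an underestimate of the optimum's coverage can be corrected by buying a few extreme objects from each group of similar objects. This idea is used here as well. Their groups are defined by size, which is why the sizes must be bounded. Here time is cut into a few blocks. On one block, all trapezoids with no corner in the block form three totally ordered families, whatever their heights. So a trapezoid needs individual attention only in the two blocks that contain its corners. The main new step shows that, after a cheap purchase, the pairs of blocks that are still linked in this way form an \emph{outerplanar} graph. A separator of three blocks then splits the instance. Recursion on balanced separators is a familiar route to quasi-polynomial schemes \cite{AW13}.

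The polynomial time algorithm solves a linear program with the job cover inequalities of \cite{Mos19}, samples once, and repairs the sample. As in \cite{BB21}, each constraint is replaced by requirements of the form ``at least $k$ trapezoids reach this height''. The new observation is that if the heights are quantiles of the fractional solution, then they form a $1$-Lipschitz function of time. Against such a function trapezoids behave like rectangles. This allows a primal-dual repair in the style of \cite{CGK10}. Its cost is bounded by a peeling argument inspired by quasi-uniform sampling \cite{Var10,CGKS12}.

\head{Other Related Work}

\head{Single Machine.} Bansal and Pruhs \cite{BP14} gave the first constant ratio, and the best ratio known in polynomial time is $4+\eps$ \cite{CMSV17}. With release dates, there is an $O(\log\log P)$-approximation \cite{BP14}, and a $(2+\eps)$-approximation in quasi-polynomial time for quasi-polynomially bounded sizes \cite{ARW25}.

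\head{Unsplittable Flow.} The covering version of unsplittable flow on a path is a special case of GSP on one machine. It has a $4$-approximation \cite{BBFNS01}, and a quasi-polynomial scheme for quasi-polynomially bounded sizes \cite{HMW14}. For the packing version, the bound on the sizes was removed by Batra et al.\ \cite{BGKMW15}.

\section{Preliminaries}

The sizes $p_j$ are positive integers given in binary, and $H=\sum_j p_j$. As in \cite{Mos19}, time consists of unit slots $1,2,\dots$. Some optimal schedule ends by time $H$, since a slot in which all machines are idle can be removed. Each $g_j$ takes non-negative integer values, has $g_j(0)=0$, and is accessed by evaluating it. The input length includes $\log H$ and the bit length of the values $g_j(H)$. The optimal cost is $\opt$. Throughout, $\eps\in(0,1]$ is a constant with $1/\eps$ an integer, $x^+=\max\{x,0\}$, and logarithms are in base $2$.

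\section{Scheduling Jobs with Deadlines}\label{sec:deadlines}

This section turns GSP into a covering problem of polynomial size. The material is standard or comes from \cite{Mos19,BB21}. Call integer deadlines \textbf{valid} if some schedule meets all of them. Let $u_j(t,b)=\min\{p_j,(t-b)^+\}$.

\begin{lemma}[\cite{Mos19,BB21}]\label{lem:valid}
Deadlines $t_j$ are valid if and only if
\begin{equation}\label{eq:valid}
\sum_j u_j(t_j,b)\ \ge\ H-mb\qquad\text{for all integers } 0\le b\le H .
\end{equation}
A schedule meeting valid deadlines can be found in polynomial time.
\end{lemma}
\begin{proof}
Join a source to job $j$ with capacity $p_j$, join $j$ to each slot $1,\dots,t_j$ with capacity $1$, and join each slot to a sink with capacity $m$. Schedules correspond to integral flows of value $H$. The smallest cut with the slot set $T$ on the source side has capacity $m|T|+\sum_j\min\{p_j,|\{1,\dots,t_j\}\setminus T|\}$. For $|T|=b$ this is minimized by $T=\{1,\dots,b\}$, which gives (\ref{eq:valid}). To find a schedule, merge the slots between consecutive deadlines, compute an integral flow, and apply the wrap-around rule \cite{McN59} in each merged interval.
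\end{proof}

\head{Levels:} By binary search, find the least integer $G\ge 0$ for which the deadlines $\max\{t\le H: g_j(t)\le G\}$ are valid. Then $G\le\opt\le nG$. If $G=0$ these deadlines are optimal, so assume $G>0$. Let $\gamma_i=(1+\eps)^i\eps G/n$, and let $L=O(\log n)$ be the least index with $\gamma_L\ge nG$. For $0\le i\le L$ put
\[
d_{j,i}=\max\{t\le H: g_j(t)\le\gamma_i\}.
\]
Giving job $j$ the \textbf{level} $i$ means giving it the deadline $d_{j,i}$ at cost $c_i$, where $c_0=0$ and $c_i=\gamma_i$ for $i\ge1$. A vector of levels is feasible if its deadlines are valid. Let $\opt'$ be the least cost of a feasible vector. The definitions give the following.

\begin{fact}\label{fact:levels}
$\opt'\le(1+\eps)\opt$. A feasible vector of cost $V$ yields a schedule of cost at most $V+\eps\,\opt$.
\end{fact}

Let $B$ consist of $0$, $H$ and all numbers $d_{j,i}$ and $d_{j,i}-p_j$ in $[0,H]$. Its elements are called \textbf{points}. Both sides of (\ref{eq:valid}) are linear between consecutive points, so it suffices to satisfy (\ref{eq:valid}) for $b\in B$. For a vector $\sigma$ of levels, the residual demand at $b$ is
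\[
D_\sigma(b)=H-mb-\sum_j u_j(d_{j,\sigma_j},b).
\]

\head{Trapezoids:} Moving the deadline of $j$ from $t$ to $t'\ge t$ increases $u_j(\cdot,b)$ by the length of $[t,t']\cap[b,b+p_j]$. This length is
\[
h(b)=\big(\min\{b-s,\ e-b,\ q\}\big)^+,\qquad\text{where } s=t-p_j,\quad e=t',\quad q=\min\{p_j,t'-t\}.
\]
Call $h$ the \textbf{trapezoid} with parameters $(s,e,q)$, and call $q$ its height. Its \textbf{corners} are $s+q$ and $e-q$, which are the numbers $t$ and $t'-p_j$ in some order. It equals $(b-s)^+$ to the left of both corners, $q$ between them, and $(e-b)^+$ to the right of both. For $\theta>0$,
\begin{equation}\label{eq:reach}
h(b)\ge\theta\quad\Longleftrightarrow\quad s\le b-\theta,\quad e\ge b+\theta\quad\text{and}\quad q\ge\theta .
\end{equation}

\section{The Approximation Scheme}\label{sec:scheme}

The scheme first cuts each job into pieces whose costs have bounded spread, similarly to \cite{AHMVW17}. The \textbf{step} $a=(j,i)$, for $1\le i\le L$, moves the deadline of $j$ from $d_{j,i-1}$ to $d_{j,i}$. Its trapezoid is $h_a$. Let $r=1/\eps^2$ and choose an offset $o\in\{0,\dots,r-1\}$. Cut the sequence of steps of each job after every index congruent to $o$ modulo $r$. The resulting runs are \textbf{items}. Step $(j,i)$ costs $c_i$ if it is first in its item, and $c_i-c_{i-1}$ otherwise. The \emph{item problem} asks for a cheapest set $Z$ of steps that consists of a prefix of each item and satisfies $\sum_{a\in Z}h_a(b)\ge D_{\mathbf 0}(b)$ for all $b\in B$.

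\begin{lemma}\label{lem:items}
A solution of the item problem yields a feasible vector of levels of no greater cost. For some offset, the item problem has a solution of cost at most $(1+\eps)\opt'$.
\end{lemma}
\begin{proof}
Give each job the level of its last step in $Z$, or level $0$ if it has none. This covers at least as much as $Z$, and a prefix that ends at index $i$ costs exactly $c_i$. Conversely, replace level $i$ by the steps $1,\dots,i$. They cost $c_i$ plus $c_{i'}$ for each index $1\le i'<i$ after which a cut is made. Averaged over the offsets, the extra cost is $\frac1r\sum_{i'<i}c_{i'}\le c_i/(\eps r)=\eps c_i$.
\end{proof}

The algorithm tries all offsets. There are at most $N=nL$ items. Items made from the same run of indices form a \textbf{class}, so there are at most $L$ classes. If the run of class $\kappa$ starts at index $i$, put $w_\kappa=\eps c_i$. With $\Lambda=(1+\eps)^r/\eps$,
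\begin{equation}\label{eq:class}
\text{each step of class $\kappa$ costs at least $w_\kappa$, and each item of class $\kappa$ costs at most $\Lambda w_\kappa$.}
\end{equation}

\head{Subproblems:} A subproblem $\Pi$ has a set of items, a set $Q\subseteq B$ of points with demands $D(b)$, and a list of \textbf{quotas}. Its items are suffixes of the original ones, so (\ref{eq:class}) still holds. A quota $(X,k)$ requires that at least $k$ steps of the set $X$ be taken. A solution consists of a prefix of each item, and it must meet all demands and quotas. To \textbf{fix} a prefix means to pay for it, remove it from its item, and lower the demands and quotas by its contribution.

\head{Informal Algorithm Description and Intuition:} The aim is to split $\Pi$ into two subproblems, each with at most three quarters of the optimal cost. The points are divided between them, and so are almost all of the items. An item in one subproblem still covers points of the other. This contribution is guaranteed by quotas, which describe it only approximately. To absorb the error, the optimal solution is first enlarged a little so that it has a surplus. The division is then chosen so that an item is kept together with the points at which the surplus cannot absorb its error.

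\subsection{Formal Algorithm Description}

Let $w=\min_\kappa w_\kappa\ge\eps^2G/n$. Let $t_0=O(\log n)$ be the least integer with $(4/3)^{t_0}w>4nG$. Set
\[
\eta=\frac{\eps}{40t_0},\quad K=\frac{6(r+1)}{\eta}+1,\quad \Gamma=K\big(3+2K(\lceil\log N\rceil+1)\big),\quad \delta=\frac{\eta}{2\Gamma\Lambda},\quad K'=\Big\lceil\frac{24}{\delta}\Big\rceil .
\]
The description refers to an optimal solution $Z$ of $\Pi$, of cost $W>0$. The algorithm does not know $Z$. To \emph{guess} a piece of information means to try all possibilities for it.

\head{Phase 1: Small classes.} A class is small if $Z$ contains fewer than $2/\delta$ of its steps. Guess the small classes and the steps that $Z$ takes from them. Fix these steps and delete the small classes. For a remaining class $\kappa$, let $N_\kappa\ge2/\delta$ be the number of its steps in $Z$, and let $M_\kappa=\lceil\delta N_\kappa\rceil$. Then $2\le M_\kappa\le2\delta N_\kappa$. By (\ref{eq:class}), each remaining item costs at most $\Lambda W/N_\kappa\le\eta W/12$.

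\head{Phase 2: Blocks.} The \textbf{tail} $T_a$ of a step $a$ is the sum of the trapezoids of $a$ and of all later steps of its item. It is again a trapezoid. An item of job $j$ has at most $r+1$ \textbf{marks}: the deadline at which each of its steps begins, and its last deadline minus $p_j$. The two corners of each of its tails are among these marks.

Sort the points of $Q$ and the marks of all items into one list, breaking ties arbitrarily. Give each mark a weight equal to the cost that $Z$ pays for its item, and give the points weight zero. Cut the list into consecutive \textbf{blocks}, closing a block as soon as its weight reaches $\eta W/6$. There are at most $K$ blocks, and each has weight at most $\eta W/3$. Guess the blocks. Let $k(a)\le k'(a)$ be the blocks that hold the two corners of $T_a$.

\head{Phase 3: Creating a surplus.} For each class $\kappa$ and block $\ell$, form the following ordered \textbf{groups} of steps of class $\kappa$. In the table, $(s,e,q)$ are the parameters of the tail $T_a$.
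\begin{center}
\begin{tabular}{llll}
group & condition on $a$ & $T_a(b)$ for $b$ in block $\ell$ & order\\ \hline
rising & $\ell<k(a)$ & $(b-s)^+$ & increasing $s$\\
flat & $k(a)<\ell<k'(a)$ & $q$ & decreasing $q$\\
falling & $k'(a)<\ell$ & $(e-b)^+$ & decreasing $e$\\
left, $f\in\mathcal F$ & $k(a)=\ell<k'(a)$, \ $2^f\le q<2^{f+1}$ & $\min\{(b-s)^+,q\}$ & increasing $s$\\
right, $f\in\mathcal F$ & $k(a)<\ell=k'(a)$, \ $2^f\le q<2^{f+1}$ & $\min\{(e-b)^+,q\}$ & decreasing $e$
\end{tabular}
\end{center}
The set $\mathcal F$ is defined below. In every group,
\begin{equation}\label{eq:chain}
\text{if $a$ precedes $a'$, then $T_a(b)\ge\tfrac12T_{a'}(b)$ for all points $b$ in block $\ell$.}
\end{equation}
Scan each group in order. On reaching a step that is not in $Z$, \textbf{upgrade} its item. Stop as soon as this scan has upgraded $M_\kappa$ distinct items, or when the group is exhausted. Each scan refers to the original $Z$.

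The flat groups are scanned first. Let $\tau_\ell$ be the largest height of a tail $T_a$ such that $a$ is left unscanned in a flat group of block $\ell$, over all classes. Put $\tau_\ell=0$ if there is none. The set $\mathcal F$ contains the integers $f$ for which $[2^f,2^{f+1})$ meets $[\tau_\ell/N,\tau_\ell]$ for some $\ell$. So $|\mathcal F|\le K(\lceil\log N\rceil+1)$, and each class has at most $\Gamma$ groups.

Let $Z^+$ consist of $Z$ and all steps of all upgraded items. Every scanned step belongs to $Z^+$. Guess the length of each scan, and fix all scanned steps together with their predecessors in their items. Let $F$ be the set of steps fixed in Phases 1 and 3, and let $Z'=Z^+\setminus F$. From now on $D$ and the quotas are those that remain after fixing $F$.

\head{Phase 4: Dividing the items.} Consider an item that still has steps, and let $a$ be the first of them. No scan reached $a$. At block $\ell$ the item is
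\begin{itemize}
\item \textbf{tame} if $a$ belongs to a group of block $\ell$;
\item \textbf{negligible} if it is not tame and the height of $T_a$ is at most $\tau_\ell/N$;
\item \textbf{active} otherwise.
\end{itemize}
The item can be active only at $k(a)$ and $k'(a)$. Its \textbf{home} is the first block at which it is active, or $k(a)$ if there is none. Guess a coloring of the blocks with colors $1$ and $2$, as provided by Lemma~\ref{lem:color} below. Let $I_x$ be the set of items that have their home, or are active, at a block of color $x$. Every item lies in $I_1$ or $I_2$, and some may lie in both.

\head{Phase 5: Quotas.} Fix a class $\kappa$ and one of the parameters $s,e,q$, and consider its values on the trapezoids $h_a$ of the steps $a\in Z'$ of class $\kappa$. Guess at most $K'+1$ of these values, including the least and the greatest, such that at most a $1/K'$ fraction of the steps fall strictly between any two consecutive ones. These are the \emph{grid values}. For any step $a$ of class $\kappa$, round $s$ up and round $e$ and $q$ down to grid values, if this is possible. The class and the rounded triple form the \textbf{type} of $a$. The formula for $h_a$, applied to the rounded triple, gives a function $\hat h_a\le h_a$ that depends only on the type. Every step of $Z'$ has a type.

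For $x=1,2$, let $Y_x$ be the set of steps of $Z'$ whose items are not in $I_x$. Guess how many steps of each type $Y_x$ contains. The subproblem $\Pi_x$ has the items $I_x$ and the points in blocks of color $x$, with demands
\[
D(b)-\sum_{a\in Y_x}\hat h_a(b).
\]
For each type, the other subproblem receives a quota: from the items outside $I_x$, it must take at least as many steps of this type as $Y_x$ contains. Finally, each old quota $(X,k)$ is split. Let $X_1$ be the steps of $X$ that lie in items of $I_1$, and let $X_2$ be the other remaining steps of $X$. Guess $|Z'\cap X_x|$ and give $\Pi_x$ the quota $(X_x,|Z'\cap X_x|)$.

\head{The Recursion:} The call $\textsc{Solve}(\Pi,t)$ has the empty set as one candidate. If $t>0$, each guess adds the candidate $F\cup\textsc{Solve}(\Pi_1,t-1)\cup\textsc{Solve}(\Pi_2,t-1)$. The call returns the cheapest candidate that solves $\Pi$, and fails if there is none. The algorithm runs $\textsc{Solve}$ on the item problem with $t=t_0$.

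\section{Bounding the Cost and Feasibility of the Scheme}

Assume that all guesses are correct. The analysis shows that the surplus is cheap, that a balanced coloring exists, and that the surplus pays for the rounding in Phase 5. Let $\Delta_\kappa(b)$ be the sum of $h_a(b)$ over the steps $a\in Z^+\setminus Z$ of class $\kappa$, and let $\Delta(b)=\sum_\kappa\Delta_\kappa(b)$. Since $Z$ solves $\Pi$,
\begin{equation}\label{eq:surplus}
\sum_{a\in Z'}h_a(b)\ \ge\ D(b)+\Delta(b)\qquad\text{for all } b\in Q.
\end{equation}

\begin{lemma}\label{lem:surplus}
The set $Z^+\setminus Z$ costs at most $\eta W$, and $Z'$ has at most $2N_\kappa$ steps of class $\kappa$. Let $b$ be a point in block $\ell$. If a step $a$ of class $\kappa$ is left unscanned in a group of block $\ell$, then $\Delta_\kappa(b)\ge\frac12M_\kappa T_a(b)$. Moreover, $\Delta(b)\ge2\tau_\ell$.
\end{lemma}
\begin{proof}
The upgraded items of class $\kappa$ cost at most $\Gamma M_\kappa\Lambda w_\kappa\le\eta N_\kappa w_\kappa$. By (\ref{eq:class}) they have at most $\eta N_\kappa$ steps, and $\sum_\kappa N_\kappa w_\kappa\le W$. This proves the first sentence.

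If $a$ is left unscanned, then the scan upgraded $M_\kappa$ distinct items. Each has a step $a'\notin Z$ that precedes $a$ in the group. The steps after $a'$ in its item are not in $Z$ either. So this item adds at least $T_{a'}(b)\ge\frac12T_a(b)$ to $\Delta_\kappa(b)$, by (\ref{eq:chain}). In a flat group the factor $\frac12$ is not needed. As $M_\kappa\ge2$, this gives $\Delta(b)\ge2\tau_\ell$.
\end{proof}

The next lemma is the core of the scheme. It is proved in Section~\ref{sec:color}.

\begin{lemma}\label{lem:color}
The blocks can be colored so that $Z'$ pays at most $3W/4$ for the items of $I_1$, at most $3W/4$ for those of $I_2$, and at most $2\eta W$ for those of $I_1\cap I_2$.
\end{lemma}

\begin{lemma}\label{lem:feasible}
The restriction of $Z'$ to $I_x$ solves $\Pi_x$. Conversely, if $Z_1$ and $Z_2$ solve $\Pi_1$ and $\Pi_2$, then $F\cup Z_1\cup Z_2$ solves $\Pi$.
\end{lemma}
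\begin{proof}
The restriction meets the quotas by their definition. Let $b$ be a point in a block $\ell$ of color $x$. By (\ref{eq:surplus}), it suffices to show that
\[
\sum_{a\in Y_x}\big(h_a(b)-\hat h_a(b)\big)\le\Delta(b).
\]
Items outside $I_x$ are tame or negligible at $\ell$. The remaining steps of an item contribute at most the tail of the first of them. So the negligible items contribute at most $N\cdot\tau_\ell/N\le\Delta(b)/2$ in total.

Now consider the steps $a\in Y_x$ in tame items of class $\kappa$. By Lemma~\ref{lem:surplus}, each has $h_a(b)\le2\Delta_\kappa(b)/M_\kappa$. Fix $\theta>0$ and suppose $\hat h_a(b)<\theta\le h_a(b)$. One of the three conditions in (\ref{eq:reach}) then holds before rounding and fails after it. If it is the first, then $s$ and $b-\theta$ lie strictly between the same two consecutive grid values. The same applies to $e$ and $b+\theta$, and to $q$ and $\theta$. So at most $3\cdot2N_\kappa/K'\le M_\kappa/4$ steps satisfy $\hat h_a(b)<\theta\le h_a(b)$. Integrating over $0<\theta\le2\Delta_\kappa(b)/M_\kappa$ bounds the error of these steps by $\Delta_\kappa(b)/2$. Summing over the classes gives $\Delta(b)/2$, as required.

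For the converse, a union of prefixes of an item is a prefix. Let $b$ have color $x$. By the new quotas, the steps that $Z_{3-x}$ takes from items outside $I_x$ cover $b$ by at least $\sum_{a\in Y_x}\hat h_a(b)$. They are disjoint from $Z_x$, which covers the rest of $D(b)$. An old quota $(X,k)$ is met because $X_1$ and $X_2$ are disjoint and $|Z'\cap X_1|+|Z'\cap X_2|\ge k$.
\end{proof}

\begin{proofof}{Theorem~\ref{thm:qptas}}
We claim that if $\Pi$ has optimal cost $W<(4/3)^tw$, then $\textsc{Solve}(\Pi,t)$ returns a solution of cost at most $(1+3\eta)^tW$. If $W=0$ the empty set is a solution. This includes the case $t=0$, since every step costs at least $w$. Otherwise consider the correct guess. By Lemmas~\ref{lem:color} and~\ref{lem:feasible}, the optimal costs $W_1,W_2$ of the subproblems are at most $3W/4$. Together with Lemma~\ref{lem:surplus} they also give
\[
\mathrm{cost}(F)+W_1+W_2\ \le\ \mathrm{cost}(Z^+)+2\eta W\ \le\ (1+3\eta)W .
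\]
The claim follows by induction and the second part of Lemma~\ref{lem:feasible}.

For the best offset, the item problem has optimal cost at most $(1+\eps)^2\opt\le4nG$. Also $(1+3\eta)^{t_0}\le1+\eps$. By Lemma~\ref{lem:items} and Fact~\ref{fact:levels}, the schedule costs at most $((1+\eps)^3+\eps)\opt$. Rescaling $\eps$ gives the ratio.

For fixed $\eps$, the numbers $L$, $t_0$, $1/\eta$ and $K$ are $O(\log n)$. Hence $\Gamma=O(\log^3n)$, and $1/\delta$ and $K'$ are $O(\log^4n)$. There are at most $L(K'+1)^3=O(\log^{13}n)$ types. Each level of the recursion adds one quota per type, so a subproblem has $O(\log^{14}n)$ quotas. A guess therefore consists of $O(\log^{14}n)$ choices, each from a list of length $n^{O(1)}$. A call makes $2^{O(\log^{15}n)}$ recursive calls, and the depth is $O(\log n)$.
\end{proofof}

\subsection{Proof of Lemma~\ref{lem:color}: A Balanced Coloring}\label{sec:color}

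Form a graph whose vertices are the blocks. Join two blocks if some item is active at both.

\begin{lemma}\label{lem:outer}
If $k<k'$ are joined and $k<\ell<k'$, then $\tau_\ell>\max\{\tau_k,\tau_{k'}\}$. Consequently the graph is outerplanar.
\end{lemma}
\begin{proof}
Take an item that is active at $k$ and $k'$. Let $a$ be its first remaining step and let $q$ be the height of $T_a$. The item is not negligible at $k$ or $k'$, so $q>\tau_k/N$ and $q>\tau_{k'}/N$. It is not tame at $k$, so $\lfloor\log q\rfloor\notin\mathcal F$. Hence $q$ lies in neither $[\tau_k/N,\tau_k]$ nor $[\tau_{k'}/N,\tau_{k'}]$, and so $q>\max\{\tau_k,\tau_{k'}\}$. On the other hand, $a$ is an unscanned member of a flat group of block $\ell$, so $q\le\tau_\ell$.

Two edges $\{k,k'\}$ and $\{\ell,\ell'\}$ with $k<\ell<k'<\ell'$ would now give both $\tau_\ell>\tau_{k'}$ and $\tau_{k'}>\tau_\ell$. So no two edges cross when the blocks are placed in order on a circle.
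\end{proof}

Outerplanar graphs have treewidth at most $2$. They therefore have the following separator property; see \cite[Chapter 7]{Cyg15}.

\begin{fact}\label{fact:sep}
For any non-negative vertex weights, the vertices of an outerplanar graph can be partitioned into $S,V_1,V_2$ such that $|S|\le3$, no edge joins $V_1$ and $V_2$, and each $V_x$ has at most $2/3$ of the total weight.
\end{fact}

\begin{proofof}{Lemma~\ref{lem:color}}
Apply Fact~\ref{fact:sep}, weighting each block by the cost that $Z'$ pays for the items whose home it is. The total weight is at most $(1+\eta)W$. Give $V_1\cup S$ color $1$ and $V_2$ color $2$.

By Phase 2, $Z$ pays at most $3\cdot\eta W/3$ for the items with a mark in $S$. So $Z'$ pays at most $2\eta W$ for them. Consider any other item. Its home and the blocks at which it is active all contain one of its marks, so they avoid $S$. If there are two such blocks, they are joined. So they all lie in one set $V_x$, and the item belongs to $I_x$ only. This proves the bound for $I_1\cap I_2$. It also shows that $Z'$ pays at most $\frac23(1+\eta)W+2\eta W\le\frac34W$ for each $I_x$, since $\eta\le1/40$.
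\end{proofof}

\section{The Polynomial Time Rounding Algorithm}\label{sec:poly}

This section proves Theorem~\ref{thm:poly}. It uses the levels of Section~\ref{sec:deadlines} with $\eps=1/200$, and does not use items.

\head{The Linear Program:} The variable $x_{j,i}\ge0$ indicates that job $j$ has level $i$, and $\sum_ix_{j,i}=1$ for each $j$. The objective is to minimize $\sum_{j,i}c_ix_{j,i}$. For each vector $\sigma$ of levels and each $b\in B$ with $D_\sigma(b)>0$ there is the constraint
\begin{equation}\label{eq:kc}
\sum_j\sum_{i>\sigma_j}x_{j,i}\,\min\big\{D_\sigma(b),\ u_j(d_{j,i},b)-u_j(d_{j,\sigma_j},b)\big\}\ \ge\ D_\sigma(b).
\end{equation}
These are essentially the job cover inequalities of \cite{Mos19}, written in terms of levels. A feasible vector of levels satisfies them without the truncation at $D_\sigma(b)$, and so also with it.

Given $x$, let $\sigma_j(x)$ be the largest $i$ with $\sum_{i'\ge i}x_{j,i'}\ge1/16$. Following \cite{CFLP00}, the ellipsoid method is run with an oracle that tests (\ref{eq:kc}) only for $\sigma=\sigma(x)$. Under any cost bound of at least $\opt'$ the program is feasible, so the method stops at a point that passes the test. Binary search on the bound gives such a point $x$ of cost $\lp\le\opt'$ in polynomial time. Fix this $x$ and $\sigma=\sigma(x)$.

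An \textbf{atom} is a pair $a=(j,i)$ with $i>\sigma_j$ and $x_{j,i}>0$. It has cost $c_a=c_i$ and \textbf{mass} $y_a=16x_{j,i}$. In this section $h_a$, with parameters $(s_a,e_a,q_a)$, is the trapezoid that moves the deadline of $j$ from $d_{j,\sigma_j}$ to $d_{j,i}$. Write $y(R)$ for the mass of a set $R$ of atoms. The atoms of one job have total mass less than $1$.

For each integer $k\ge1$ such that the total mass is at least $8k$, define
\[
\theta_k(b)=\max\big\{\theta: y(\{a:h_a(b)\ge\theta\})\ge8k\big\},\qquad B_k=\{b\in B:\theta_k(b)>0\}.
\]
There are at most $n/8$ such $k$. An atom \textbf{$k$-serves} $b\in B_k$ if $h_a(b)\ge\theta_k(b)$. A job $k$-serves $b$ if its current level is an atom that does. Let $A_k(b)$ be the set of atoms that $k$-serve $b$, so $y(A_k(b))\ge8k$.

\subsection{Formal Algorithm Description}

The algorithm first samples. Independently for each job, it selects the atom $a$ of that job with probability $y_a$, and leaves the job at level $\sigma_j$ with the remaining probability. It then runs rounds $k=1,2,\dots$. Round $k$ raises some levels so that every $b\in B_k$ is $k$-served by at least $k$ jobs.

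Since $\theta_{k-1}\ge\theta_k$, every $b\in B_k$ is $k$-served by at least $k-1$ jobs when round $k$ begins. Let $U$ be the set of points for which the number is exactly $k-1$. An atom \textbf{helps} $b\in U$ if it $k$-serves $b$ and its job does not do so at the start of the round. Round $k$ uses Lemma~\ref{lem:repair} to find atoms that together help all of $U$, and raises their jobs to them.

\subsection{Bounding the Cost and Feasibility of the Rounding}

\begin{lemma}\label{lem:ranks}
If for all $k$ every $b\in B_k$ is $k$-served by at least $k$ jobs, then the levels are feasible.
\end{lemma}
\begin{proof}
Fix $b$ with $D=D_\sigma(b)>0$. The $k$th largest contribution of a job to $b$, beyond that of $\sigma$, is at least $\theta_k(b)$. So it suffices to show $\sum_k\theta_k(b)\ge D$. Let $Y(\theta)=y(\{a:h_a(b)\ge\theta\})$. Then $Y(\theta)<8+8\,|\{k:\theta_k(b)\ge\theta\}|$, and (\ref{eq:kc}) gives
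\[
16D\ \le\ \int_0^DY(\theta)\,d\theta\ \le\ 8D+8\sum_k\theta_k(b).\qedhere
\]
\end{proof}

The next lemma removes the slopes of the trapezoids from the problem.

\begin{lemma}\label{lem:rect}
For each $k$ and each atom $a$ there is a set $I_a$ of consecutive points of $B_k$ such that $a$ $k$-serves $b$ if and only if $b\in I_a$ and $q_a\ge\theta_k(b)$.
\end{lemma}
\begin{proof}
Every $h_a$ is $1$-Lipschitz, and hence so is the quantile $\theta_k$. Thus $b-\theta_k(b)$ and $b+\theta_k(b)$ are both non-decreasing in $b$. The first two conditions in (\ref{eq:reach}) therefore define a suffix and a prefix of $B_k$. Let $I_a$ be their intersection.
\end{proof}

\begin{lemma}\label{lem:repair}
In round $k$, suppose that $\xi\ge0$ satisfies $\sum_{a\text{ helps }b}\xi_a\ge1$ for all $b\in U$. Then atoms of total cost at most $2k\sum_ac_a\xi_a$ that together help all of $U$ can be found in polynomial time.
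\end{lemma}
\begin{proof}
Start with dual values $\pi_b=0$. While some point of $U$ is not helped, take such a point $t$ with $\theta_k(t)$ largest. Raise $\pi_t$ until some atom $a$ that helps $t$ has $\sum_{b\text{ helped by }a}\pi_b=c_a$, and add $a$. Afterwards, go through the added atoms in reverse order and drop each one that is not needed. By weak duality $\sum_b\pi_b\le\sum_ac_a\xi_a$. So it suffices to show that each chosen point $t$ is helped by at most $2k$ of the final atoms.

Each final atom $a$ has a private point $b_a\in U$, which is helped by no other final atom and by no atom added before $a$. The final atoms belong to distinct jobs, because a higher atom of a job helps every point that a lower one helps. If $a$ helps $t$, then $a$ was added after $t$ was chosen. So $b_a$ was not yet helped at that time, and $\theta_k(b_a)\le\theta_k(t)$.

Consider the final atoms $a$ that help $t$ and have $b_a\ge t$. Let $b^*$ be the least of their private points. For each of them, $I_a$ contains $t$ and $b_a$, and hence $b^*$. Also $q_a\ge\theta_k(t)\ge\theta_k(b^*)$. So they all $k$-serve $b^*$, yet only one helps it. The others must belong to the $k-1$ jobs that already $k$-serve $b^*$. Hence there are at most $k$ such atoms. The case $b_a<t$ is symmetric.
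\end{proof}

It remains to find a cheap $\xi$. One atom may serve very many points, so a union bound over points is too weak. The following lemma, proved in Section~\ref{sec:cores}, makes each atom responsible for only $O(k)$ events. It depends on $x$ but not on the sample.

\begin{lemma}\label{lem:cores}
For each $k$, one can in polynomial time assign to every atom at most $16k+5$ sets of atoms, called its $k$-cores, each of mass at least $7k-1$, such that the following holds. For every $b\in B_k$, the atoms of $A_k(b)$ that have a $k$-core contained in $A_k(b)$ have total mass at least $k$.
\end{lemma}

\begin{proofof}{Theorem~\ref{thm:poly}}
Call a $k$-core \emph{poor} if fewer than $k$ of its atoms were sampled. In round $k$, let $\xi_a$ be $y_a$ times the number of poor $k$-cores of $a$. Let $b\in U$. Sampled atoms belong to distinct jobs and levels only rise, so at most $k-1$ atoms of $A_k(b)$ were sampled. Every $k$-core inside $A_k(b)$ is therefore poor. By Lemma~\ref{lem:cores}, the atoms of $A_k(b)$ with a poor $k$-core have mass at least $k$. At most $k-1$ of this mass belongs to the jobs that already $k$-serve $b$, and the rest helps $b$. So Lemma~\ref{lem:repair} applies. The final levels are feasible by Lemma~\ref{lem:ranks}, and they cost at most
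\[
\Psi=(\text{cost of the sample})+\sum_k2k\sum_ac_ay_a\cdot(\text{number of poor $k$-cores of } a).
\]

In the sample, job $j$ has level $i>\sigma_j$ with probability $16x_{j,i}$. By the choice of $\sigma_j$, it has level $\sigma_j$ with probability at most $16x_{j,\sigma_j}$. So the sample has expected cost at most $16\,\lp$. Also $\sum_ac_ay_a\le16\,\lp$.

The number $X$ of sampled atoms in a $k$-core is a sum of independent indicators, one for each job, with mean at least $7k-1$. For $k=1$ the core is poor with probability at most $\rho_1=\exp(-6)$. For $k\ge2$, Markov's inequality applied to $13^{-X}$ bounds the probability by
\[
\rho_k=13^{k-1}\exp\big(-\tfrac{12}{13}(7k-1)\big).
\]
Thus $\mathrm E[\Psi]\le(16+\sum_k\alpha_k)\,\lp$, where $\alpha_k=32k(16k+5)\rho_k$. Here $\alpha_1<1.67$ and $\alpha_2<0.19$. For $k\ge2$,
\[
\frac{\alpha_{k+1}}{\alpha_k}\le\frac32\cdot\frac{53}{37}\cdot13\exp\Big(-\frac{84}{13}\Big)<\frac1{20}.
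\]
So $\mathrm E[\Psi]\le(16+1.67+0.2)\,\lp\le17.9\,\lp$.

Given the choices of some of the jobs, the probability that a core is poor can be computed by dynamic programming over the other jobs. The method of conditional expectations therefore finds a sample with $\Psi\le17.9\,\lp$ in deterministic polynomial time. By Fact~\ref{fact:levels}, the schedule costs at most $(17.9(1+\eps)+\eps)\opt<18\,\opt$.
\end{proofof}

\subsection{Proof of Lemma~\ref{lem:cores}: Constructing the Cores}\label{sec:cores}

Fix $k$ and omit it from ``$k$-serves''. For a set $R$ of atoms, call $b\in B_k$ \textbf{critical} if $7k\le y(R\cap A_k(b))\le8k+1$.

\begin{lemma}\label{lem:peel}
For every non-empty $R$, one can find an atom $a\in R$ and at most $16k+5$ sets of mass at least $7k-1$ such that, for every critical point $b$ served by $a$, one of the sets is contained in $A_k(b)$.
\end{lemma}
\begin{proof}
If $y(R)<7k$ there are no critical points, so assume $y(R)\ge7k$. Give each gap between consecutive points of $B_k$ the mass of the atoms $a\in R$ whose interval $I_a$ starts or ends at that gap. The total is at most $2y(R)$. Go through the gaps from left to right, and cut at a gap as soon as the mass seen since the last cut, including this gap, exceeds $1$. This splits $B_k$ into at most $2y(R)+1$ cells. In each cell, the atoms of $R$ whose interval meets the cell without containing it have mass at most $1$.

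Consider a cell that has critical points. Let $b^+$ and $b^-$ be critical points in it with the largest and the smallest value of $\theta_k$. The \emph{core} of the cell is the set of atoms of $R$ that serve $b^+$ and whose interval contains the cell. It has mass at least $7k-1$. By Lemma~\ref{lem:rect}, each of its atoms serves every critical point of the cell.

Say that an atom of $R$ \emph{touches} the cell if it serves one of its critical points. If such an atom's interval contains the cell, then the atom serves $b^-$. So the atoms that touch the cell have mass at most $(8k+1)+1$. The number of cells that an atom of $R$ touches, averaged by mass, is therefore at most
\[
\frac{(8k+2)(2y(R)+1)}{y(R)}\ \le\ 16k+4+\frac{8k+2}{7k}\ <\ 16k+6 .
\]
Take an atom that touches at most $16k+5$ cells, together with the cores of those cells.
\end{proof}

\begin{proofof}{Lemma~\ref{lem:cores}}
Start with $R$ equal to the set of all atoms. Repeatedly apply Lemma~\ref{lem:peel}, assign the sets to the atom that it returns, and remove that atom from $R$. Fix $b\in B_k$. The quantity $y(R\cap A_k(b))$ starts at $8k$ or more and falls to $0$ in steps smaller than $1$. So it is at least $8k$ at the first moment when it is at most $8k+1$. From then until it falls below $7k$, the point $b$ is critical. The atoms of $A_k(b)$ removed during this period have mass at least $k$, and each has a core contained in $A_k(b)$.
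\end{proofof}

\section{Conclusion}

This paper showed that GSP on identical machines can be approximated within $1+\eps$ in quasi-polynomial time and within $18$ in polynomial time. It also showed that a common release date is necessary for any constant ratio.

The main open question is whether there is a polynomial time approximation scheme. Such a scheme would apply to the covering version of unsplittable flow on a path, where the ratio $4$ of \cite{BBFNS01} is still the best known in polynomial time. A smaller goal is to match the single machine ratio of $4+\eps$ on $m$ machines. With release dates, it is open whether the lower bound of Theorem~\ref{thm:hard} can be matched.

\appendix

\section{Hardness of the GSP on Identical Machines with Release Dates}\label{sec:hard}

The reduction is from set cover with $\nu$ elements and $\mu$ sets. For some constant $c_0>0$, this problem is NP-hard to approximate within $c_0\log(\nu+\mu)$ \cite{RS97,DS14}.

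\begin{proofof}{Theorem~\ref{thm:hard}}
Let $S_1,\dots,S_\mu$ be non-empty sets whose union is $\{1,\dots,\nu\}$. Use $m=\nu+1$ machines, and let $L_e=(\mu+1)^{e-1}$. The time line has a \emph{window} for each set $S_j$, followed by a \emph{free period} of the same length. The window of $S_j$ consists of one \emph{segment of type $e$}, of length $L_e$, for each $e\in S_j$. Let $\lambda_e$ be the total length of the segments of type $e$, and let $T$ be the length of the time line. Each job has a due date, and it costs its weight if it is late and $0$ otherwise. There are three kinds of jobs.
\begin{itemize}
\item Each segment of type $e$ has $m-e$ \emph{blockers}. They are released at its start, are due at its end, and have size $L_e$ and weight $\mu+1$.
\item The \emph{set job} $j$ is released at the start of the window of $S_j$ and is due at its end. Its size is the length of the window and its weight is $1$.
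\item The \emph{element job} $e$ is released at $0$ and is due at $T$. It has size $T-\sum_{f\le e}\lambda_f+L_e$ and weight $\mu+1$.
\end{itemize}
The number of jobs and the bit length of all numbers are polynomial in $\nu+\mu$.

A cover by $k$ sets gives a schedule of cost $k$. Run the blockers on time. This leaves $f$ machines in each segment of type $f$. Run the element jobs $1,\dots,f-1$ on $f-1$ of them, and run all element jobs during the free periods. A set job outside the cover uses the last machine throughout its window. A set job in the cover runs late, in its free period. Element job $e$ still needs $L_e$ units. It receives them on the last machine, in the segment of type $e$ of a set in the cover that contains $e$.

Conversely, consider a schedule of cost at most $\mu$. All blockers and element jobs are on time. We claim that the sets with late jobs form a cover. Suppose that they miss the element $e$, and consider the segments of types at most $e$. For $i\le e$, element job $i$ must run in these segments for at least $\sum_{i<f\le e}\lambda_f+L_i$ units. Summing over $i$, the element jobs need at least
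\[
\sum_{f\le e}(f-1)\lambda_f+L_e
\]
units there. A blocker or a set job that is on time runs during the whole of its segment or window. So a segment of type $f$ offers $f-1$ machines to the element jobs, and one more if the set job of its window is late. No window of a late job has a segment of type $e$. The total offered is thus at most
\[
\sum_{f\le e}(f-1)\lambda_f+\mu\sum_{f<e}L_f\ =\ \sum_{f\le e}(f-1)\lambda_f+L_e-1,
\]
a contradiction.

So every schedule yields a cover whose size is at most its cost; if the cost exceeds $\mu$, take all the sets. The two optima are equal, and $\log n=O(\log(\nu+\mu))$. The theorem follows.
\end{proofof}

\end{document}
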